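# Irreducibility of Severi varieties in the multiples of a K3 polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $n\ge1$ and $\varepsilon>0$ we prove that, on a general K3 surface $(X,L)$ of sufficiently large genus $p$, the integral curves of geometric genus $g$ in $|nL|$ form an irreducible family whenever $g\ge\varepsilon p$. For each $n$, this solves the Severi problem in $|nL|$ for all but a vanishing proportion of the possible numbers of nodes.

## 1. Introduction

This article shows that the nodal curves in a multiple of the polarization of a K3 surface form a single family, for almost every number of nodes. We work over $\mathbb C$ and write $V_g(\beta)$ for the variety of integral curves of geometric genus $g$ in $|\beta|$.

**Theorem A.** *Fix $n\ge1$ and $\varepsilon>0$. Let $p$ be sufficiently large and let $(X,L)$ be a general primitively polarized K3 surface with $L^2=2p-2$. Then $V_g(nL)$ is irreducible for*
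$$\varepsilon p\le g\le n^2(p-1)+1 .$$

**Theorem B.** *Fix $n$ and let $p$ be sufficiently large. On every K3 surface with $\operatorname{Pic}X=\mathbb ZL$, $L$ ample and $L^2=2p-2$, the variety $V_g(nL)$ is irreducible or empty for $g\ge4n(p-1)$.*

By Chen [Ch], the varieties in Theorem A contain curves with $\delta=n^2(p-1)+1-g$ nodes. Uniform position [ACGH, III.1] then shows that the integral $\delta$-nodal curves in a general $\delta$-dimensional subsystem of $|nL|$ have full symmetric monodromy.

Our starting point is Vainsencher's enumeration of such curves for $\delta\le6$, which was motivated by K3 surfaces [V]. His formulas have been extended to all $\delta$ for sufficiently ample systems [Tz], [KST], and for primitive classes on K3 surfaces [BL]. They do not say whether the curves counted belong to one family. In the plane they do, by Harris [Ha]. For K3 surfaces the question has been studied at length, in part because Dedieu [De] related the non-primitive case to rational self-maps.

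Bruno and Lelli-Chiesa [BLC] proved irreducibility for $n=1$ and $g\ge4$. The earlier results of Keilen [Kei], Kemeny [Kem] and Ciliberto–Dedieu [CD] require $\delta$ to be at most about a quarter of the arithmetic genus. For arbitrary $n$ and large $p$, Keilen's bound is about $12n^2p/121$.

The difficulty for $n>1$ is of the kind that limited the formulas of [V]: limit curves can have multiple components. These may be rigid curves whose singularities are unknown. Our main new step is to deal with such limits without classifying them. We show that their obstructions can be absorbed by one large component, at the cost of fixing a few of its jets (§3). We can then trade the nodes of a curve for one point of high multiplicity (§4), split off a smooth curve (§5), and argue by induction (§6). A specialization of the surface gives Theorem A (§7).

Splitting off a curve and moving its points of attachment by monodromy follows Harris [Ha] and Caporaso–Harris [CH]. Our twisting is modelled on limit linear series [EH] and reduced divisors on graphs [BN]. Killing obstructions by extra points of attachment is an idea of Graber–Harris–Starr [GHS].

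## 2. Notation and basic definitions

Let $X$ be a projective K3 surface with symplectic form $\sigma$. Through §6 we assume given an ample class $H$ such that
$$H\cdot R\ge h:=H^2\quad\text{for every curve }R\subset X.\tag{1}$$
Degrees are taken with respect to $H$. We fix $\nu$, consider only curves of degree $\le\nu h$, and let $h$ be large. Such a curve has at most $\nu$ components, counted with multiplicity. If it is integral, its multiplicities are at most $m_0:=\nu\sqrt h+2$.

A number is *small* if it is $O(\sqrt h)$. The constant may depend on $\nu$ and on the constants in the smallness hypotheses at hand, but not on $X$. An effective divisor on a curve is small if its degree is.

Put $k=\lfloor(h-5)/4\rfloor$. By [BS], an ample class of square $\ge4k+5$ on a K3 surface is $k$-very ample unless some curve has degree $<2k+2$. Thus $H$ is $k$-very ample. Call a smooth curve *flexible* if its gonality exceeds $k$. On such a curve, small divisors do not move and impose independent conditions on the canonical system. A smoothing of a nodal curve with a flexible component is flexible.

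We write $\operatorname{Ram}$ for the divisor of zeros of the differential of a map.

**2.1. Lemma.** *Let $f:A\to X$ be a nonconstant map of degree $e$ from a smooth curve of genus $\gamma$.*

1. *If $f$ is birational onto its image and $\gamma>e$, then $A$ is flexible. Smooth members of $|H|$ are flexible too.*
2. *$\deg\operatorname{Ram}\le2\gamma+\text{small}$.*

*Proof.* Suppose $f$ is birational and $\varphi:A\to\mathbb P^1$ has degree $r\le k$. Then $\varphi_*f^*H$ is generically generated by sections. So $e+1-\gamma\ge r$, which proves the first claim. The canonical bundle of a smooth member of $|H|$ is $k$-very ample, which proves the second.

For part 2, the subbundle $\Theta=T_A(\operatorname{Ram})\subset f^*T_X$ has quotient $\Theta^{-1}$. It assigns to each point of $A$ a subscheme of $X$ of length two, with ideal $I=(u^2,v)$. Take the largest $i$ with $i(i+1)\le k$. The spaces $H\otimes\mathcal O/I^i$ form a globally generated bundle on $A$. The monomial $u^av^b$, where $a+2b<2i$, contributes $H\otimes\Theta^{b-a}$ to its determinant. Hence
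$$i(i+1)\big(e-\tfrac{2i+1}6\deg\Theta\big)\ge0 .$$
So $2-2\gamma+\deg\operatorname{Ram}\le6e/(2i+1)$. $\square$

Let $S$ be $X$ or its blowup at a point, with exceptional curve $E$; put $E=0$ if $S=X$. Suppose $f:A\to S$ is birational onto a non-exceptional curve. Contracting a first order deformation of $f$ with $\sigma$ gives a section of
$$\omega_A(-\operatorname{Ram}-f^*K_S).\tag{2}$$
At a general point of a family, these sections form the tangent space to the family of images [AC]. The same holds on any blowup of $X$.

Let $f:\Sigma\to S$ be a map from a marked nodal curve. Some nodes at which $f$ is unramified may be declared *ordinary*. The rest are *special*, and by default all nodes are special. The *weight* of $f$ is the sum of:

- the number of marks and special nodes;
- the genera of the contracted components;
- the degrees of $\operatorname{Ram}$ on the normalizations of the other components.

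**2.2. Lemma.** *Take an irreducible family of stable maps of genus $g$ with a small number of marks. Suppose that the images contain $E$ with small multiplicity and move in dimension $\ge g-\text{small}$. Then the general member has small weight. Moreover $g-\sum g_R$ is small, where the $g_R$ are the geometric genera of the components $R$ of its reduced image.*

*Proof.* Let $\rho_R$ be the degree of $\operatorname{Ram}$ on the normalization of $R$. By (2), Clifford's theorem and 2.1, the dimension is at most
$$\sum\max(0,g_R-\rho_R/2)\le\sum(g_R-\rho_R/2)+\text{small}.$$
So $g-\sum g_R$ and $\sum\rho_R$ are small. The former bounds the number of loops in the dual graph and the genera of the contracted components. By Riemann–Hurwitz, the ramification of the other components over their images is small too. Stability then bounds the number of nodes. $\square$

Let $\Omega'$ be the sheaf equal to $\Omega_\Sigma$ near the ordinary nodes and to $\omega_\Sigma(\text{marks})$ elsewhere. Set
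$$\mathcal K=R\mathcal Hom([f^*\Omega_S\to\Omega'],\mathcal O_\Sigma),\qquad \mathcal A=\ker(f^*\Omega_S\to\Omega')\otimes\omega_\Sigma ,$$
with $\Omega'$ in degree $0$. Then $H^1(\mathcal K)$ is the space of first order deformations of $f$, logarithmic at the special nodes, and $H^2(\mathcal K)$ contains the obstructions. For a line bundle $\mathcal O(Z)$, the space $H^2(\mathcal K(-Z))$ is dual to $H^0(\mathcal A(Z))$.

The form $\sigma$ gives a section of $\mathcal A$. On the normalization of a noncontracted component,
$$\text{sections of }\mathcal A\text{ are sections of }f^*K_S(\operatorname{Ram}+\text{special nodes}).\tag{3}$$
At an ordinary node $\mathcal A$ is invertible. Declaring that node special has the same effect on $\mathcal A$ as normalizing it.

**2.3. Lemma.** *Let $f$ be stable, and let $Z\ge0$ be supported on the marks, with $h^0(\mathcal A(Z))=1$. Then the space of stable maps with a parametrization of $Z$ is smooth at $f$. The jets $f|_Z$ and the smoothing parameters of the special nodes are part of a coordinate system. If $X$ moves in a family in which the class of $f$ stays algebraic, the space is smooth over the base.*

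*Proof.* Let $X$ vary in its 20-dimensional Kuranishi family. The class stays algebraic only over a hypersurface. Hence the space of maps to a fixed surface has, at each point, dimension at least its virtual dimension plus one. Over a base as in the statement, add the dimension of the base.

Fixing $f|_Z$ and preserving the special nodes lowers the virtual dimension by the number of equations imposed. The resulting locus has obstruction space $H^2(\mathcal K(-Z))$, of dimension one. So its tangent space has dimension its virtual dimension plus one. Comparing the two statements proves the lemma. $\square$

**2.4. Pinned families.** Let $D$ be a disjoint union of schemes $\operatorname{Spec}\mathbb C[z]/(z^a)$, of small total length, and fix $j:D\to S\setminus E$. Consider maps $f:\Sigma\to S$ from smooth connected curves, birational onto a curve other than $E$, together with an embedding $D\subset\Sigma$ such that $f|_D=j$. A *pinned family* $U$ is an irreducible component of the space of these.

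The points of $D$ serve as marks. Let $\overline U$ be the closure in the space of marked stable maps, and let $|U|$ be its image in the linear system. For $S=X$ and $D=\emptyset$ we recover the components of $V_g(\beta)$.

Let $g$ be the genus and $m=\deg f^*E$. As in 2.3, $\dim U\ge g-\deg D-m$. The fibres of $U\to|U|$ have dimension at most $\deg D$. So, by 2.2, the general member has small ramification.

Suppose it is flexible. Then 2.3 applies with any small number of further jets. Hence, away from the marks, it is an immersion with nodal image, avoids any given finite set, and is transversal to any given curve. Its nodes outside $j(D)$ sweep out $S$. The tangent space of $|U|$ is $H^0(\omega(-D-\operatorname{Ram}-f^*E))$, so
$$\dim|U|=g-d-m,\qquad d:=\deg(D+\operatorname{Ram}).\tag{4}$$
The number $d$ depends only on $j$.

## 3. Basic setup

A *core* of a map $f:\Sigma_0\to S$ is a connected subcurve $B$ whose components are smooth, flexible and mapped birationally, and whose nodes are exactly the ordinary nodes. We allow chains of contracted rational curves to be inserted at special nodes first; they do not count towards the weight. Let $N$ be the union of the other components. The points of $B\cap N$ are the *necks*.

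Let $T$ be a reduced germ and $t$ a function vanishing at its origin. Let $\pi:\Sigma\to T$ be a family of marked nodal curves with a map to $S$. Assume that:

- near each special node of the central fibre $\Sigma_0$, the family is $zw=t$;
- $\Sigma_0$ has small weight and a core $B$.

The components of $N$ then extend over $\{t=0\}$ to Cartier divisors on $\Sigma$. Let $D$ be a small divisor supported on the marks.

**3.1. Lemma.** *There is a divisor $Y\ge N$, supported on $N$ and with $Y\cdot B$ small, such that $\mathcal K'=\mathcal K(-D-Y)$ has the following properties.*

1. *$R^2\pi_*\mathcal K'\cong\mathcal O_T$, and $R^1\pi_*\mathcal K'$ commutes with base change.*
2. *$R^1\pi_*\mathcal K\to R^1\pi_*(\mathcal K|_{D+Y})$ is onto.*
3. *$H^1(\Sigma_0,\mathcal K')\to H^1(B,\mathcal K'|_B)$ is onto.*

*Proof.* Let $\mathcal A_N$ be the kernel of $(f^*\Omega_S\to\Omega')|_N$, tensored with $\omega_{\Sigma_0}$. For each component $A\subset N$, let $a_A\ge0$ bound the degrees of the line subbundles of the corresponding kernel on the normalization of $A$, twisted by $D$.

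If $A$ is not contracted, use (3). If it is contracted, take $a_A=\deg\omega_{\Sigma_0}(D)|_A$ when this is positive, and $0$ otherwise. The inserted rational curves have $a_A=0$, so $\sum a_A$ is small. Let $n_A$ be the number of necks on $A$.

Start with $Y=N$, which satisfies
$$Y\cdot A\ge-a_A-n_A\quad\text{for all }A\subset N.\tag{5}$$
Suppose $\mathcal A_N(D+Y)$ has a nonzero section, with support $\Gamma$. Replace $Y$ by $Y+\Gamma$. On a component $A\subset\Gamma$ the section vanishes where $A$ meets $N-\Gamma$, so (5) persists. On the other components $Y\cdot A$ does not decrease.

By (5), $0\le Y\cdot B=-\sum Y\cdot A$ stays small, and the numbers $Y\cdot A$ take finitely many values. They determine $Y$, because the intersection form on $N$ is negative definite. So the process stops, with $H^0(\mathcal A_N(D+Y))=0$. By duality this gives part 3.

A section of $\mathcal A(D+Y)$ on $\Sigma_0$ now vanishes on $N$. By (3) and flexibility it is a multiple of $\sigma$ on $B$. So $h^2(\Sigma_0,\mathcal K')=1$, and pairing with $\sigma$ gives an isomorphism $R^2\pi_*\mathcal K'\to\mathcal O_T$. This proves part 1. The isomorphism factors through $R^2\pi_*\mathcal K$, which proves part 2. $\square$

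**3.2. Proposition.** *Let $f_t$ be an arc in a pinned family $U$, whose limit $f_0\in\overline U$ has small weight and a core $B$. There is a small divisor $Z$ on $B$, with support the marks and necks on $B$, with the following property. Let $\Lambda$ be the germ of the space of deformations of $f_0|_B$ that fix $f_0|_Z$. Then the arc extends to a family $f_{t,s}$ in $\overline U$, $s\in\Lambda$, such that:*

- *$f_{0,s}$ is the deformation $B_s$ glued to the fixed map on $N$;*
- *for $t\ne0$, all special nodes are smoothed and the jets along $D$ are still $j$.*

*The same holds, with $D=\emptyset$, for a component of the space of birational maps to the fibres of a family of K3 surfaces with special fibre $X$.*

*Proof.* After a base change, insert rational chains so that the total space of the arc is regular at the special nodes. Let $M$ be the germ of the space of maps from fibres of the versal deformation of the new central fibre. Let $\tau_q$ be the smoothing parameters of its special nodes.

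Form $M'$ by adjoining to $M$ a variable $t$ and units $u_q$ with $\tau_q=u_qt$. The arc lifts to $M'$. Let $T\subset M'$ be the reduced closure of the part lying over $U$. Apply 3.1, and put $Z=(D+Y)|_B$. The germ $\Lambda$ is smooth by 2.3.

By 3.1 there are sections $\xi_1,\dots,\xi_l$ of $R^1\pi_*\mathcal K'$ inducing a basis of the tangent space of $\Lambda$. Each is a first order deformation of the family. So it gives a derivation $\xi:\mathcal O_M\to\mathcal O_T$ with $\xi\tau_q=c_q\tau_q$. Extend it by $\xi t=0$ and $\xi u_q=c_qu_q$. It does not move $f|_D$, so it is tangent to $U$ at general points. It is therefore a vector field on $T$.

Move the arc by the flows of $\xi_1,\dots,\xi_l$. These preserve $t$ and the jets along $D$. On $\{t=0\}$ they also preserve the map on $N$ and the jets along $Z$, since the $\xi_i$ vanish on $D+Y$. So the flows through $f_0$ parametrize $\Lambda$. In a family of surfaces, use the relative complex $\mathcal K$; the vector fields are then vertical. $\square$

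**3.3. Proposition.** *Let $W$ be a prime divisor in $\overline U$ whose general member has small weight and an irreducible core. Then $N$ is connected or empty. This remains true if the points over $E$ are also marked.*

*Proof.* Normalize $\overline U$ near a general point of $W$ and make a base change. We get a smooth germ $T$ with coordinates $(t,w_i)$, where the $w_i$ come from the space of marked stable maps. The stable nodes have parameters $\tau_q=u_qt^{l_q}$ with $l_q\ge2$. Insert rational chains and apply 3.1, including all the marks in $D$.

Suppose $N=N_1\sqcup N_2$ with both parts nonempty. Let $\xi_0\in R^1\pi_*\mathcal K$ be the Kodaira–Spencer class of $t\partial_t$. Its value at the origin is $\theta_1+\theta_2$. Here $\theta_i$ is supported at the nodes on $N_i$: it rescales their smoothing parameters and does nothing else.

By 3.1(2), there is a class $\xi$ equal to $\xi_0$ on the connected components of $D+Y$ that meet $N_1$, and zero on the others. Then $\xi(0)-\theta_1$ comes from $H^1(\Sigma_0,\mathcal K')$. By 3.1(1) we may therefore arrange that $\xi(0)=\theta_1$.

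Tangency to $U$ is a separate condition on the jet at each mark, so $\xi$ is tangent to $U$. Hence it is the class of a meromorphic vector field
$$v=a\,t\partial_t+\sum b_i\,\partial_{w_i}.$$
The functions $b_i=v(w_i)$ are regular and vanish at the origin. The function $v(\log\tau_q)$ is regular, with value $l_q$ at the origin if $q$ is on $N_1$, and $0$ if $q$ is on $N_2$. So $a$ is regular, with both $a(0)=1$ and $a(0)=0$. This is absurd. $\square$

## 4. Multiple points

In this section $U$ is a pinned family on $X$ of degree $e$ and genus $g\ge2e-\text{small}$. We assume:
$$\text{the non-integral curves have codimension}>3m_0+3\text{ in }|U|.\tag{6}$$
Let $S$ be the blowup at a point outside $j(D)$. Let $V$ be a pinned family on $S$, with the same $j$, whose curves project to a subvariety of $|U|$ of codimension $\le2m_0+1$. Write $g_V$ for its genus and $m=\deg f^*E$.

A *jump with $b$ necks* in $V$ is a family of maps $B\cup E$ in $\overline V$ of the following kind. The curve $B$ is a general member of a pinned family $V'$ with the same $j$, and is glued to $E$ at $b$ of its $m+1$ points over $E$. So $V'$ has genus $g_V-b+1$. By (4), $\dim|V'|=\dim|V|-b$.

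**4.1. Example.** In a complete linear system of smooth curves, a jump has $m+1$ necks; compare the triple point in [V, 2.1]. A jump with one neck occurs when a further branch moves through the centre of the blowup. It raises the multiplicity at the cost of one parameter and no genus.

**4.2. Remark.** Suppose a member of $\overline V$ of small weight consists of an irreducible core carrying all the marks, and of rational trees, each mapped into $E$ with degree $0$ or $1$. On such a tree $H^1(f^*T_S)=0$. So a section of $\mathcal A$ vanishing on the core is zero, and 2.3 applies for all small $Z$ on the core.

Locally, $\overline V$ is then defined by a condition on the jets along $D$ alone. Inside $\overline V$ we may therefore smooth any nodes, deform the core near $E$, and restore the jets $j$, all independently.

Let $\widehat V\subset|V|\times E^m$ be the closure of the locus of curves transversal to $E$, with their ordered intersection points.

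**4.3. Lemma.** *Let $W\subset\widehat V$ be a prime divisor whose general curve is not transversal to $E$.*

1. *Suppose this curve contains $E$. Then the corresponding stable map is a core $B$ carrying the pinned marks, with one rational tree of degree one over $E$ attached at $b$ necks. Let $c$ be the sum of $(\text{contact order}-1)$ over the points of $B$ on $E$. Then the image of $W$ has codimension $b+c$ in $|V|$, and the points of $B$ over $E$ have distinct images.*
2. *Otherwise the source is smooth. The curve has either one simple tangency with $E$, or one node on $E$ with branches transversal to $E$.*

*Proof.* By (6) the general image in $X$ is integral. By 2.2 the weight is small, and by 2.1 the normalization $B$ of that image is a core.

For part 1, mark the points over $E$. Then $N$ is connected by 3.3, so it maps into $E$ and the pinned marks lie on $B$. Let $\mu\ge1$ be its degree over $E$ and $g_N$ its arithmetic genus. The points of $B$ over $E$ other than the necks are transversal and carry one mark each. Say there are $\alpha$ of them. Then
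$$g_V=g_B+g_N+b-1,\qquad m+\mu=\alpha+b+c .$$

The family of sources is smooth near the pinned marks. So the sections (2) tangent to $W$ vanish there on a divisor of degree $d$, as those tangent to $V$ do. They also vanish on $f^*E$, and $c$ more times because the tangencies persist. Hence the image of $W$ in $|V|$ has dimension at most
$$g_B-d-(m+\mu)-c .$$
The dimension is smaller still if two points of $B$ over $E$ have the same image. The positions of the marks on $N$ add at most $m-\alpha$ parameters. Therefore
$$\dim|V|-1=\dim W\le\dim|V|-g_N-2\mu+1 .$$
So $\mu=1$, $g_N=0$, and equality holds throughout.

For part 2, use only the pinned marks. By 3.3, $N$ is empty or maps to a single point. That point cannot lie outside $E$, since 3.2 would then give members of $W$ transversal to $E$. So the pinned marks are on $B$. The failure of transversality imposes a condition, so $\dim W\le g_B-d-m-1$. Thus $g_B=g_V$ and $N$ is empty. The last assertion follows from 4.2. $\square$

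The linear projection $C\mapsto C\cap E$ has base points on $|V|$, because $\dim|V|>m$. Their preimage in $\widehat V$ is a divisor. So by 4.3 and 4.2, *$V$ has a jump*.

**4.4. Lemma.** *Suppose $V$ has no jump with one neck. Then the monodromy on the $m$ points over $E$ is the full symmetric group. If the general curve has a node outside $j(D)$, then some member of $V$ has a node on $E$ as in 4.3(2).*

*Proof.* By 4.3 the curves containing $E$ have codimension $\ge2$. Normalize $|V|$ in a Galois extension over which the $m$ points are rational. Let $T$ be the preimage of a general two-dimensional linear section. Let $\mathcal C\to T$ be the normalized family of curves, with its map $\phi:\mathcal C\to S$.

The tangent plane of $T$ at a general point gives a general pencil of normal sections. So $\phi$ is a submersion along the general fibre, away from the marks. By (6) and the hypothesis, no vertical divisor of $\mathcal C$ maps onto a curve. The Stein factorization of $\phi$ is therefore unramified over $S$ in codimension one. As $S$ is simply connected, $\phi$ has connected fibres.

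The set $\phi^{-1}(E)$ is the union of the closures $X_1,\dots,X_m$ of the $m$ sections. Join $a$ to $a'$ when $X_a\cap X_{a'}$ contains a curve dominating $E$. The resulting graph is connected.

Such a curve cannot lie over a single point $o\in T$. Indeed, $o$ would be a general point of a codimension two component of the locus of curves containing $E$. By 4.3, one of the limit stable maps at $o$ has $b+c=2$. Since $b\ne1$, it is $B\cup E$ with two necks. This map is isolated among the stable maps with the same image, so by Zariski's main theorem it is the only limit at $o$. Then $m-1$ of the sections converge at $o$ to the other $m-1$ points of $B\cap E$. Only one $X_a$ can reach a general point of $E$ over $o$.

Every edge thus comes from a divisor as in 4.3(2), along which two sections meet in the source. This is a simple tangency, and it contributes the transposition $(a\,a')$. The first assertion follows.

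For the second, take the closure of the set of pairs (curve, node outside $j(D)$). It maps onto $S$, so the preimage of $E$ has dimension $\dim|V|-1$. By 4.3, curves containing $2E$ do not occur in codimension two. So this preimage projects onto a divisor of $|V|$. Apply 4.3(2) and 4.2. $\square$

**4.5. Proposition.** *There is a pinned family $V'$ on $S$, of genus $g-\text{small}$, whose curves project into $|U|$ and whose general curve is smooth outside $j(D)$.*

*Proof.* Start with $V=U$, viewed on $S$. As long as $V$ has a jump with one neck, replace $V$ by $V'$. Each step raises $m$ and the codimension by one, so this stops with $m\le m_0$. Now take a jump with the least number $b\ge2$ of necks. The codimension of $V'$ is $m+b\le2m_0+1$, so the lemmas apply to $V'$.

The family $V'$ has no jump with one neck. Otherwise $\overline V$ would contain a core with two copies of $E$, attached at $b$ necks and at one neck respectively. Smoothing the $b$ necks by 4.2 would give a jump of $V$ with one neck.

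Suppose the general curve of $V'$ had a node outside $j(D)$. By 4.4 we can move a node onto $E$ so that both its branches are necks. The limit in $\overline V$ has a contracted rational curve meeting $E$ once and the core twice. Smooth these last two nodes by 4.2. This gives a jump with $b-1$ necks, a contradiction. $\square$

## 5. Splitting off a curve

A *split map* is a stable map $H\cup C\to X$ with these properties:

- $H$ is a smooth member of $|H|$;
- $C$ is smooth, flexible and mapped birationally, with small ramification;
- $C$ carries all the marks, with the jets $j$;
- the two curves are glued at $r\ge h$ transversal points.

**5.1. Lemma.** *Let $U$ be a pinned family on $X$. Suppose $\overline U$ contains a map of small weight with core $H\cup G$, where $H\in|H|$ is smooth and meets $G$ in $r\ge h$ ordinary nodes. Suppose that $H$ has no marks or necks, and that $f(G)$ has multiplicity one in the image. Then $\overline U$ contains a split map.*

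*Proof.* Apply 3.2. By 2.3, the smoothing parameters of any $r-1$ of the ordinary nodes are independent on $\Lambda$. So there is an arc $(t,s(t))$ along which these $r-1$ nodes persist.

The last node persists too. Cut the curve along its vanishing circle, and cap the piece near $H$ with a small disc. The resulting cycle is homologous to $H$, so $\sigma$ has integral zero over it, and hence over the disc. But the integral over the disc is a unit times the smoothing parameter.

For $t\ne0$ we obtain $H\cup C$, with $C$ smooth, flexible and birational, and with the jets $j$. By 3.1(1) and 2.3, $\overline U$ contains all nearby maps with the same jets. So we may take $C$ general in a pinned family. Its ramification is then small, by 2.4. $\square$

**5.2. Proposition.** *Let $U$ be a pinned family on $X$ of degree $e$ and genus $g\ge2e-\text{small}$. Then $\overline U$ contains a split map.*

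*Proof.* We use induction on $\nu$.

*Suppose (6) fails.* By 2.2, $\overline U$ contains a map of small weight with non-integral image and with $\sum g_R\ge2e-\text{small}$. Some component $B$ has degree $e_B\le e-h$ and genus $\ge2e_B-\text{small}$. It is mapped birationally, and it is a core.

By 3.2, $\overline U$ contains $B'\cup N$ for all $B'$ in a pinned family through $B$. By induction $B'$ degenerates to a split map, which we take general. Glue $N$ to it and apply 5.1.

*Suppose (6) holds.* Let $B$ be a general curve of the family $V'$ in 4.5, of genus $g'$.

**Step 1: a complete linear system.** Blow up the singular points of $B$, including the infinitely near ones. Let their multiplicities be $m_1,m_2,\dots\ge2$. Each point is either fixed or lies on a previous exceptional curve. So fixing the first $i$ of them costs at most $i$ parameters. By (2),
$$g'-\text{small}-i\le g'-(m_1+\dots+m_i),$$
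as long as $m_1+\dots+m_i\le k$. Since $2\le m_i\le m_0$, induction on $i$ shows that the whole sum is small.

Next blow up along each marked branch as many times as the length of $D$ there. On the resulting surface $S'$ the curve $B$ is smooth. Both $K_{S'}\cdot B$ and the number of blowups are small. The members of $|B|$ near $B$ are smooth and have the jets $j$. So $|B|$ projects into $|U|$.

**Step 2: the system $|B-H|$.** Put $A=B-H$. By Riemann–Roch,
$$\dim|A|\ge A^2/2-\text{small},\qquad A^2/2\ge g-e+h/2-\text{small}.\tag{7}$$
Write a general member as $M+\Phi$, with $\Phi$ the fixed part. Since $\dim|M|>\nu$, the system $|M|$ is not composed with a pencil. So $M$ is integral. We claim that $\Phi$ is exceptional.

Let $R\subset S'$ be a non-exceptional integral curve of degree $\le\nu h$, with multiplicities $r_i$ at the centres. Then $\sum r_i(r_i-1)=O(h)$. By Cauchy–Schwarz, $K_{S'}\cdot R=\sum r_i=o(h)$. So $R^2\ge-o(h)$, and some class $R'=R+o(1)H$ has nonnegative square. The Hodge index theorem gives
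$$2(R'\cdot B)(H\cdot B)\ge(R'\cdot H)\,B^2 .$$
As $B^2\ge4e-\text{small}$, we get $R\cdot B\ge2H\cdot R-o(h)$, that is, $A\cdot R\ge H\cdot R-o(h)$. Also $A$ is nonnegative on exceptional curves. Hence
$$A^2-M^2=A\cdot\Phi+M\cdot\Phi\ge H\cdot\Phi-o(h).$$

On the other hand, by (2), $\dim|M|$ is at most the geometric genus of $M$. That genus is at most $M^2/2+o(h)$. With (7) this gives $H\cdot\Phi=o(h)$. By (1), $\Phi$ is exceptional.

**Step 3: the limit.** Let $G$ be the normalization of $M$. It has degree $e-h$ and genus $\ge g-e+h/2-\text{small}$, so it is flexible. Let smooth members of $|B|$ tend to $H+M+\Phi$, with $H$ general, and take a limit in $\overline U$.

In this limit, $H$ is attached only to $G$, at all $e-h\ge h$ intersection points. The other components are contracted. The arithmetic genus of $H\cup G$ is $g(G)+e-h/2\ge g-\text{small}$, and it is at most $g$. So the contracted part has small weight, and $g(G)-\dim|M|$ is small. By 2.2, $G$ has small ramification. Apply 5.1. $\square$

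## 6. Surfaces without curves of low degree

**6.1. Theorem.** *Fix $\nu$ and let $(X,H)$ satisfy (1), with $h$ sufficiently large. If $e=H\cdot\beta\le\nu h$ and $g\ge2e$, then the space of birational maps from smooth curves of genus $g$ in the class $\beta$ is irreducible or empty.*

*Proof.* We use induction on $\nu$. Let $U$ be a component. By 5.2, $\overline U$ contains a map $H\cup C$ glued at $r\ge2$ points, with $C$ flexible.

By 2.3 the space of stable maps is smooth there. So we may deform $H$ and $C$, and take $C$ nodal and general in its own family. By uniform position, the triples consisting of $H$, a member $C$ of that family, and $r$ of their intersection points form an irreducible variety. All of them therefore lie in $\overline U$.

Suppose $r\ge3$ and the image of $C$ has a node. Move $H$ through the node so that both branches are points of attachment. The limit has a contracted rational curve with three special nodes. The remaining $r-2\ge1$ nodes are ordinary, so $h^0(\mathcal A)=1$. Hence $\overline U$ is the only component through this limit.

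The same limit arises in another way. Smooth the node of the image of $C$, which 2.3 allows. Attach $H$ at the $r-2$ old points and at one of the two points near the former node. So these maps lie in $\overline U$, and we have lowered $r$ by one. Repeat until $r=2$ or $C$ is embedded. The genus of $C$ is then
$$\min\{\,p_a(\beta-H),\ g-h/2-2\,\},$$
which does not depend on $U$.

If $C$ is embedded, it varies in an open subset of $|\beta-H|$. Otherwise its genus is at least $2(e-h)$, and it varies in an irreducible family by induction. In both cases every component $\overline U$ contains the same irreducible family of maps $H\cup C$. The general member of that family is a smooth point of the space of stable maps. So $U$ is unique. $\square$

Taking $H=L$ proves Theorem B.

## 7. General surfaces

We now prove Theorem A. Put $\eta=\min(1,\varepsilon/2n)$ and consider the even lattice with basis $L,H$ and
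$$L^2=2p-2,\qquad L\cdot H=\lfloor\eta p\rfloor,\qquad h=H^2=2\lfloor\eta^2p/8\rfloor .$$
Here $\Delta_0=(L\cdot H)^2-L^2h\sim\eta^2p^2/2$, so the lattice is hyperbolic. Every even hyperbolic lattice of rank two is the Picard lattice of a K3 surface [Mo]. Let $X$ be such a surface, with $H$ nef.

For large $p$, no $(-2)$-class is orthogonal to a point of the segment from $H$ to $L$. Indeed, nonzero lattice vectors orthogonal to such a point have square $\le-cp$, for a fixed $c>0$. So $H$ and $L$ are ample.

If $R=aL+bH$ is an integral curve with $a\ne0$, then $(H\cdot R)^2=hR^2+a^2\Delta_0>h^2$. So (1) holds. The ratio $nL\cdot H/h$ is bounded, and $g\ge\varepsilon p\ge2nL\cdot H$. Thus 6.1 applies to $nL$ on $X$.

Join $(X,L)$ to a general polarized K3 surface by a family over a smooth curve $\Delta$. After a base change, the components of the Severi variety of the geometric generic fibre give distinct components $\mathcal V$ of the relative space of birational maps.

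It suffices to prove that each $\overline{\mathcal V}$ contains the unique component on $X$ given by 6.1. Indeed, by 2.3 the relative space is smooth at a general point of that component.

**Step 1: a split limit.** The images of the maps in $\overline{\mathcal V}$ move in dimension $g$ on $X$. Take a general such map. By (2), the geometric genera of the components of its reduced image add up to $g$, and these components move independently in complete families. So the dual graph is a tree and the contracted components are rational. The weight is small by 2.2. If the source is smooth we are done.

Otherwise choose a component $B$ whose genus is at least twice its degree. It is a core, and by 2.4 its image is smooth at the images of the necks. By 3.2 and 5.2, $\overline{\mathcal V}$ contains
$$H\cup\Gamma,\qquad\Gamma=C\cup N,$$
where $H\cup C$ is a split map and $N$ is attached only to $C$. Take $H$ general, and $C$ general with its jets. Then at most one point of $C$ lies over the image of any node of $\Gamma$.

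**Step 2: moving the points of attachment.** Suppose $H$ is attached to $C$ along a set $P$ of at least three transversal points, and to $N$ at a small number of general points $z_1,\dots,z_i$. We show that, inside $\overline{\mathcal V}$ and with $\Gamma$ fixed, one point of $P$ can be exchanged for a general point of any noncontracted component of $N$.

Pick $z\in P$. By 3.2 and 2.3, with core $H\cup C$, there is an arc in $\overline{\mathcal V}$ along which $z$ is the only node that persists. Normalizing it gives maps of genus $g-1$ with two points $z,y$ of equal image.

Let $\mathcal N$ be the component, containing this arc, of the relative space of such triples $(f,z,y)$. Gluing $z$ to $y$ sends $\mathcal N$ into $\overline{\mathcal V}$. This is because the space of stable maps is smooth along the arc for $t\ne0$, by 3.1(1).

Call $(H'\cup\Gamma,z,y)$ *admissible* if:

- $H'\in|H|$ is smooth, $y\in H'$, $z\in\Gamma$, and $f(z)=f(y)$;
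- $H'$ is attached at $z_1,\dots,z_i$ and at $|P|-1$ transversal points of $C$;
- none of these points of attachment lies over $f(z)$.

Here $z$ may be a node of $\Gamma$. The closure $\overline{\mathcal N}$ contains an admissible triple.

Given one, choose a general arc of $\mathcal N$ tending to it, and apply 3.2 to the underlying maps of genus $g-1$. On the regular model of the resulting family, consider the equation $f_{t,s}(z')=f_{t,s}(y')$, with $y'$ near $y$ and $z'$ near the preimage of $z$. The parameters $s$ can move $H'$ normally at $y$ while fixing $C$. So the solutions form a connected manifold. It contains the arc, and hence lies in $\overline{\mathcal N}$.

Thus $\overline{\mathcal N}$ contains all nearby admissible triples with $H'$ in a linear system $\mathcal L\subset|H|$, defined by fixing small jets at $z_1,\dots,z_i$.

For a component $A$ of $\Gamma$, the admissible triples with $H'\in\mathcal L$ and $z\in A$ form an irreducible variety. This follows from $k$-very ampleness and uniform position on $C$. The variety contains triples with $z$ at any given node of $\Gamma$ on $A$, since at most one point of $C$ lies over $f(z)$ and $|P|-1<H\cdot C$.

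So inside $\overline{\mathcal N}$ we can move $z$ along $A$ to a node, and then repeat the argument to pass to the next component. As $\Gamma$ is connected, $z$ reaches a general point of any component. Gluing gives the desired exchange.

**Step 3: smoothing.** On each noncontracted component $A\subset N$, place more points of attachment than
$$\deg\operatorname{Ram}_A+\#\{\text{nodes of }\Gamma\text{ on }A\}.$$
This takes a small number of the $r\ge h$ points available. Declare the nodes on $H$ ordinary and the nodes of $\Gamma$ special.

A section of $\mathcal A$ is a multiple of $\sigma$ on $H\cup C$; subtract that multiple. By (3) the difference vanishes on every noncontracted component. It then vanishes on the contracted ones, which form rational trees. So $h^0(\mathcal A)=1$.

By 2.3 the relative space of stable maps is smooth over $\Delta$ at this point, of relative dimension $g$. So $\overline{\mathcal V}$ contains a neighbourhood of the point. A general nearby map to $X$ has no special nodes, and its components are mapped birationally. Since these maps move in dimension $g$, (2) shows that no node remains. Hence $\overline{\mathcal V}$ contains the component given by 6.1. $\square$

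## 8. Final comments

Two ranges remain open. The first is $g<\varepsilon p$. We need the genus to exceed twice the degree with respect to $H$, and $H^2$ must be large compared with the number of components a limit curve can have.

The second is fixed $p$ with $n\to\infty$. There the divisor $Y|_B$ of 3.1 may have degree beyond the gonality of the core, so it may move, and 3.1(1) can fail. The bound on $p$ in our proof is effective in principle, but the constants grow at each step of the induction in 5.2, and we have not computed it.
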